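\documentclass{article}
\usepackage[round,authoryear]{natbib}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\psil}{p_{\mathrm{sil}}}
\allowdisplaybreaks

\title{Lower and upper bounds for gradient descent with adaptive stepsizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On smooth convex functions, the best rate that $T$ steps of gradient descent can
attain with a predetermined stepsize schedule is now known to be
$\Theta(T^{-\psil})$, where $\psil=\log_2(1+\sqrt2)$. The lower bounds behind
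this result need the whole schedule in advance. For stepsizes that react to the
observed function values and gradients, the only general obstruction has been
the classical $\Omega(T^{-2})$ bound. We prove a lower bound of
$\Omega(T^{-5/3})$ for every deterministic adaptive rule with nonnegative
stepsizes, valid even for the best iterate. Thus no such rule matches momentum.
We also show that the exponent $5/3$ cannot be lowered to $\psil$: there is an
adaptive rule with rate $O(T^{-\psil-\varepsilon_0})$ for an absolute constant
$\varepsilon_0>0$. Finally, we show that $\psil$ remains the optimal exponent for
the best iterate of a predetermined nonnegative schedule.
\end{abstract}

\section{Introduction}

Let $f:\R^d\to\R$ be convex with $L$-Lipschitz gradient, and suppose that we wish
to solve
\begin{equation}
 \text{minimize}_{x\in\R^d}\quad f(x).
\end{equation}
Given a starting point $x_0$ and a budget of $T$ iterations, gradient descent
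(GD) computes
\begin{equation}
 x_{t+1}=x_t-\eta_t\nabla f(x_t),\qquad 0\le t<T.
 \label{eq:gd}
\end{equation}
The choice $\eta_t=1/L$ gives an objective gap of order $T^{-1}$. Momentum
improves this to $T^{-2}$ \citep{nesterov}, which no first-order method can beat
\citep{ny}.

\subsection{Motivation: from stepsize schedules to stepsize rules}

Part of the speedup of momentum is available from the stepsizes alone. Write
\[
 \rho\coloneqq1+\sqrt2,\qquad \psil\coloneqq\log_2\rho=1.27155\ldots
\]
Schedules with occasional long steps attain the rate $O(T^{-\psil})$
\citep{ap,gsw,zj}. \citet{mc} were the first to separate schedules designed for a
prescribed horizon from momentum: they proved a last-iterate lower bound of
$\Omega(T^{-p})$ for every $p>\sqrt{2+\sqrt3}\approx1.9319$. The exponent was
soon lowered \citep{yl1,jcy,yl2}, and \citet{jh} obtained the sharp bound
$\Omega(T^{-\psil})$.

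In all of these results, the hard function is built after the entire schedule has
been read. Many familiar stepsizes are instead computed during the run. Examples
are the Polyak stepsize, the Barzilai--Borwein stepsize \citep{bb}, and the rule
of \citet{mm}. This leads to a question left open by \citet{mc}:
\begin{quote}
\emph{Do the barriers for plain GD survive when each stepsize may depend on
everything observed so far?}
\end{quote}

\subsection{This paper}

\paragraph{Main contributions.}
We show that a polynomial separation from momentum survives, while the silver
barrier does not.
\begin{itemize}
\item Every deterministic rule with nonnegative stepsizes has worst-case error
$\Omega(T^{-5/3})$, even at its best iterate. This removes the assumption of a
predetermined schedule from the theorem of \citet{mc}, with a smaller exponent
and in the same dimension $T+1$.
\item Some deterministic rule has worst-case last-iterate error
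$O(T^{-\psil-\varepsilon_0})$. By the lower bound of \citet{jh}, it is
polynomially faster than every predetermined schedule.
\item For predetermined nonnegative schedules, the best iterate has worst-case
error $\Omega(T^{-\psil}(\log T)^{-2/5})$. This determines the exponent in a
second open problem of \citet{mc}.
\end{itemize}
We do not determine the optimal exponent for adaptive rules. Our results place it
in the interval $(\psil,5/3]$.

\paragraph{Organization.}
Section~\ref{sec:main} states the theorems and outlines their proofs, and
Section~\ref{sec:related} discusses earlier work. Sections~\ref{sec:online}
and~\ref{sec:scales} prove the lower bounds. Section~\ref{sec:upper} constructs
the adaptive rule, and Section~\ref{sec:discussion} lists open problems. Two
computations are deferred to the appendices.

\paragraph{Notation.}
We write $\cF_{0,L}(\R^d)$ for the convex functions on $\R^d$ that have an
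$L$-Lipschitz gradient and attain their minimum. Norms are Euclidean,
$u_+\coloneqq\max\{u,0\}$, and $\log$ is the natural logarithm.

\section{Main results}
\label{sec:main}

\subsection{Main theorems}

A \emph{stepsize rule} is a sequence of maps
$\mathcal A_0,\ldots,\mathcal A_{T-1}$ with values in $[0,\infty)$, used in
\eqref{eq:gd} through
\[
 \eta_t=\mathcal A_t\Big(\big(x_s,f(x_s),\nabla f(x_s)\big)_{0\le s\le t}\Big).
\]
The maps are otherwise arbitrary. They may depend on $T$, $d$, $L$ and the
initial distance $R$. Predetermined schedules correspond to constant maps.

\begin{theorem}
\label{thm:lower}
Let $T\ge1$, $d\ge T+1$, $L,R>0$ and $x_0\in\R^d$. For every stepsize rule there
are $f\in\cF_{0,L}(\R^d)$ and a minimizer $x_\star$ of $f$, with
$\|x_0-x_\star\|=R$, such that
\[
 \min_{0\le t\le T}\big\{f(x_t)-f(x_\star)\big\}\ge\frac{LR^2}{300\,(T+1)^{5/3}}.
\]
\end{theorem}

\begin{remark}
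The hard function always has minimum value zero. Hence the theorem also covers
rules that know the optimal value, such as the Polyak stepsize. It does not cover
line searches that query points other than the iterates.
\end{remark}

One might hope that Theorem~\ref{thm:lower} holds with $\psil$ in place of $5/3$.
The next theorem rules this out.

\begin{theorem}
\label{thm:upper}
There are absolute constants $\varepsilon_0,C>0$ with the following property. For
every $T\ge1$ and $L>0$ there is a stepsize rule, using only the numbers $f(x_s)$
and $\|\nabla f(x_s)\|$, such that
\[
 f(x_T)-f(x_\star)\le CL\|x_0-x_\star\|^2\,(T+1)^{-\psil-\varepsilon_0}
\]
for every $d$, every $f\in\cF_{0,L}(\R^d)$, every minimizer $x_\star$ and every
$x_0$.
\end{theorem}

The gain $\varepsilon_0$ in our construction is small, about $10^{-4}$. Its
significance is that it is positive. Selecting the output adaptively, with the
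stepsizes fixed in advance, gives no such gain.

\begin{theorem}
\label{thm:best}
There is an absolute constant $c>0$ with the following property. For every
$T\ge3$, $L,R>0$ and $\eta\in[0,\infty)^T$, there are $d\ge1$,
$f\in\cF_{0,L}(\R^d)$, a minimizer $x_\star$ and a point $x_0$ with
$\|x_0-x_\star\|=R$ such that
\[
 \min_{0\le t\le T}\big\{f(x_t)-f(x_\star)\big\}
 \ge cLR^2\,T^{-\psil}(\log T)^{-2/5}.
\]
\end{theorem}

\paragraph{Comparison with the sharp bound for schedules.}
For the last iterate of a predetermined schedule, the bound of \citet{jh} is
optimal up to a constant. It does not imply Theorem~\ref{thm:lower}, and by
Theorem~\ref{thm:upper} it is false for adaptive rules. Our proofs of
Theorems~\ref{thm:lower} and~\ref{thm:upper} are self-contained. The proof of
Theorem~\ref{thm:best} combines our construction with a counting theorem of
\citet{jh}.

\subsection{Proof strategy}

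\paragraph{A chain built online.}
We start from the chain of one-sided Huber functions of \citet{jcy}. Each link
has a constant gradient during its \emph{lifetime}, measured in total stepsize.
Its last step activates the next link. A long lifetime forces a small slope, so
one would like to match each lifetime to the future stepsizes. Against a rule
these are unknown, and we guess the lifetimes at random.

\paragraph{Memoryless guesses.}
We arrange that the remaining lifetime, weighted by the squared slope, is always
exponential with rate $\lambda$. Up to a correction due to smoothness, a
normalized step $h$ then multiplies the expected squared slope by
$\mu(\lambda h)$, where
\begin{equation}
 \mu(u)\coloneqq\frac12\int_0^\infty\max\Big\{(s-u)_+^2,\frac{u^2}4\Big\}e^{-s}\,ds
 =\frac{u^2}8+\Big(1+\frac u2\Big)e^{-3u/2}.
 \label{eq:mu}
\end{equation}
We place all outcomes of the guesses in orthogonal subspaces of one deterministic
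function. The rule must use the same stepsize in every subspace, so it cannot
react to an individual guess.

\paragraph{The exponent $5/3$.}
The factor $\mu(\lambda h)$ plays the role that $(1-\lambda h)^2$ plays for
quadratics, but it has no zero at which a rule could aim. We average $\log\mu$
over $\lambda$ with density proportional to $\lambda^{-1-q}$. This gives the
exponent $1/q$ whenever $\int_0^\infty u^{-1-q}\log\mu(u)\,du\ge0$, and we verify
this inequality for $q=3/5$.

\paragraph{Beating the silver rate.}
We perturb three levels of the silver recursion, lengthening an inner step and
shortening the outer one. This saves iterations, but it can break the inequality
that certifies the recursion. The rule detects this from one observable number.
In the bad case it runs a very short extra block, which turns the deficit into a
much larger surplus. That surplus pays for a longer next step, so iterations are
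saved in both cases.

\section{Related work}
\label{sec:related}

\paragraph{Lower bounds for predetermined schedules.}
\citet{mc} introduced hard instances in which selected long steps move the
trajectory to new coordinates. \citet{yl1} reached the exponent $1.6342$, and
\citet{jcy} reached $\log_2(1+\sqrt3)$. \citet{yl2} obtained $\psil+o(1)$ by
turning the gradient just before each selected step, which uses advance knowledge
of that step. \citet{jh} removed the remaining loss, also for negative stepsizes
and strongly convex functions, and they survey further intermediate results. The
chain \eqref{eq:chain} and its one-step dynamics are due to \citet{jcy}. We add
the online choice of its parameters, the random lifetimes and the orthogonal
mixture.

\paragraph{Acceleration by long steps.}
The silver schedule is due to \citet{ap}. \citet{gsw} and \citet{zj} developed
general rules for joining schedules. The certified blocks of
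Section~\ref{sec:upper} are a trajectory-wise form of the $s$-composable
schedules of \citet{gsw}, and our balanced join is their $s$-join. The new
ingredient is to keep the slack in the join inequality and to branch on it.

\paragraph{Other related models.}
Answering queries before the function is fixed is the resisting-oracle method of
\citet{ny}. Averaging logarithmic contraction factors over curvatures is
classical for quadratics, and \citet{aprandom} use it for random stepsizes on
separable functions. The anytime setting \citep{tsai,yl2} concerns one infinite
predetermined schedule and is different from ours.

\section{Normalized setup and an online construction}
\label{sec:online}

If $F$ is convex and $1$-smooth, then $f(x)=LR^2F(x/R)$ is convex and $L$-smooth.
GD on $f$ with stepsizes $\eta_t$ is the dilation by $R$ of GD on $F$ with
stepsizes $h_t=L\eta_t$, and the observations in the two runs determine each
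other. We therefore take $L=1$ from now on, and $R=1$ in the lower bounds. Put
\[
 Q(\lambda)\coloneqq1+2\lambda+2\lambda^2 .
\]
This section proves the following statement.

\begin{proposition}
\label{prop:oracle}
Let $\omega$ be a Borel probability measure on $(0,\infty)$, let $d\ge T+1$, and
let $x_0\in\R^d$. For every stepsize rule there are $f\in\cF_{0,1}(\R^d)$ and a
minimizer $x_\star$, with $f(x_\star)=0$ and $\|x_0-x_\star\|=1$, such that the
stepsizes $h_s$ chosen by the rule on $f$ satisfy
\begin{equation}
 f(x_t)\ge\frac14\int\frac{\lambda}{Q(\lambda)^{t+1}}
 \prod_{s<t}\mu(\lambda h_s)\,\omega(d\lambda),\qquad 0\le t\le T.
 \label{eq:oracle}
\end{equation}
\end{proposition}

\subsection{A Huber chain built online}
\label{sec:chain}

For $\delta\ge0$ let $\psi_\delta(z)\coloneqq\int_0^z\min\{u_+,\delta\}\,du$.
On $\R^{T+2}$, with coordinates $x^{(0)},\ldots,x^{(T+1)}$, consider
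\begin{equation}
 F(x)=\frac14\sum_{k=0}^{T}\psi_{\delta_k}\big(x^{(k)}-x^{(k+1)}-c_k\big),
 \qquad \delta_k,c_k\ge0.
 \label{eq:chain}
\end{equation}
We call the $k$th summand \emph{link} $k$, and the argument of
$\psi_{\delta_k}$ its \emph{margin}. The function $F$ is convex and nonnegative,
and $F(0)=0$. It is $1$-smooth because each $\psi_\delta$ is $1$-smooth and
$\sum_k(x^{(k)}-x^{(k+1)})^2\le4\|x\|^2$.

In this subsection and the next, $h_0,\ldots,h_{T-1}\ge0$ are fixed numbers,
which we read one at a time. Let $x_0=(1,0,\ldots,0)$. At time $t$, links
$0,\ldots,k$ have been specified for some $k=k_t\le t$, and link $k$ has a
remaining lifetime $\tau_t\ge0$. We maintain two invariants:
\begin{enumerate}[label=(\roman*)]
\item for $s\le t$, we have $0\le x_s^{(k+1)}\le x_t^{(k+1)}$, and
$x_s^{(j)}=0$ for all $j\ge k+2$;
\item the margin of link $k$ at $x_t$ is at least $\delta_k(1+\tau_t/2)$.
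\end{enumerate}
To start, pick any $\tau_0\ge0$ and set $k_0=0$, $c_0=0$ and
$\delta_0=2/(\tau_0+2)$.

Given $h=h_t$, obtain $x_{t+1}$ by a gradient step on the sum of the specified
links. By (ii), link $k$ is in its affine region. Hence coordinate $k+1$ rises by
exactly $h\delta_k/4$. Coordinate $k$ falls by at most $h\delta_k/4$, because
link $k-1$ can only push it upward. So the margin of link $k$ falls by at most
$h\delta_k/2$. Put $\zeta\coloneqq(h/2-2)_+$ and distinguish two cases.
\begin{itemize}
\item \emph{Keep.} If $\tau_t\ge h+\zeta$, set $k_{t+1}=k$ and
$\tau_{t+1}=\tau_t-h$.
\item \emph{Renew.} Otherwise pick any $\tau_{t+1}\ge0$, set $k_{t+1}=k+1$, and
specify the next link by
\begin{equation}
 c_{k+1}=x_t^{(k+1)},\qquad \delta_{k+1}=\frac{h\,\delta_k}{2(\tau_{t+1}+2)}.
 \label{eq:renew}
\end{equation}
\end{itemize}
After a renewal, the new link has margin
$h\delta_k/4=\delta_{k+1}(1+\tau_{t+1}/2)$ at $x_{t+1}$. Thus both invariants
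persist in both cases. By (i), the new link has nonpositive margin at
$x_0,\ldots,x_t$, so it changes no earlier value or gradient. Links that are
never specified receive $\delta_k=c_k=0$.

It follows that $x_0,\ldots,x_T$ is the GD trajectory of the final function $F$,
and that $F(x_t)$ and $\nabla F(x_t)$ are determined before $h_t$ is read. Since
$\psi_\delta(z)=\delta z-\delta^2/2$ for $z\ge\delta$, invariant (ii) gives
\begin{equation}
 F(x_t)\ge\tfrac18\,\delta_{k_t}^2\,\tau_t .
 \label{eq:value}
\end{equation}

\subsection{Random lifetimes}

\begin{lemma}
\label{lem:random}
Let $\lambda>0$. One can draw $\tau_0$ from a law depending only on $\lambda$,
and each renewed lifetime $\tau_{t+1}$, independently of the past, from a law
depending only on $(\lambda,h_t)$, so that
\[
 \E F(x_t)\ge\frac{\lambda}{4\,Q(\lambda)^{t+1}}\prod_{s<t}\mu(\lambda h_s),
 \qquad 0\le t\le T.
\]
\end{lemma}

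\begin{proof}
Let $\sP(ds)=\lambda e^{-\lambda s}ds$ on $[0,\infty)$, and let
$N\coloneqq\int(s+2)^2\,\sP(ds)=2Q(\lambda)/\lambda^2$. We choose the laws so
that, for some numbers $W_t$,
\begin{equation}
 \E\big[\delta_{k_t}^2\,\varphi(\tau_t)\big]=W_t\int\varphi\,d\sP
 \qquad\text{for every Borel }\varphi\ge0.
 \label{eq:memoryless}
\end{equation}
Drawing $\tau_0$ from $(s+2)^2\sP(ds)/N$ gives \eqref{eq:memoryless} at $t=0$,
with $W_0=4/N$.

Assume \eqref{eq:memoryless} at time $t$, and write $h=h_t$. Define
\[
 \Psi(s)\coloneqq\begin{cases}(s-h+2)^2,&s\ge h+\zeta,\\ h^2/4,&s<h+\zeta,\end{cases}
 \qquad M\coloneqq\frac1N\int\Psi\,d\sP .
\]
The choice $\zeta=(h/2-2)_+$ ensures that
\[
 \Psi(s)\ge(s-h+2)^2\,\mathbf 1_{s\ge h}
 \qquad\text{and}\qquad
 \Psi(s)\ge\max\{(s-h)_+^2,\,h^2/4\}.
\]
Integrating these two bounds gives
\begin{equation}
 M\ge e^{-\lambda h},\qquad M\ge\frac{\mu(\lambda h)}{Q(\lambda)}.
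 \label{eq:M}
\end{equation}

We claim that \eqref{eq:memoryless} can be maintained with $W_{t+1}=MW_t$. If
$h=0$, nothing changes and $M=1$. Let $h>0$. By \eqref{eq:M}, the measure
$\nu(ds)\coloneqq(M-e^{-\lambda h}\mathbf 1_{s\ge\zeta})\,\sP(ds)$ is
nonnegative. By the definition of $M$,
\[
 V\coloneqq\int(s+2)^2\,\nu(ds)=\frac{h^2}4\,\sP\big([0,h+\zeta)\big)>0.
\]
At a renewal, draw $\tau_{t+1}$ from $(s+2)^2\nu(ds)/V$. By \eqref{eq:renew}, the
renewed outcomes contribute
\[
 W_t\,\sP\big([0,h+\zeta)\big)\,\frac{h^2}{4}\cdot\frac1V\int\varphi\,d\nu
 =W_t\int\varphi\,d\nu
\]
to $\E[\delta_{k_{t+1}}^2\varphi(\tau_{t+1})]$. The kept outcomes contribute
$W_te^{-\lambda h}\int_\zeta^\infty\varphi\,d\sP$. The sum is
$MW_t\int\varphi\,d\sP$, which proves the claim.

Finally, \eqref{eq:value} and \eqref{eq:memoryless} give
$\E F(x_t)\ge W_t/(8\lambda)$. The lemma follows from
$W_0=2\lambda^2/Q(\lambda)$ and \eqref{eq:M}.
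\end{proof}

\subsection{Proof of Proposition~\ref{prop:oracle}}

\noindent\textbf{Step 1: one function for all outcomes.}
Let $\Omega$ be a probability space carrying $\lambda\sim\omega$ and $T+1$
independent uniform variables. We generate the lifetimes of
Lemma~\ref{lem:random} from these variables by inverse distribution functions.
For fixed $h_0,\ldots,h_{T-1}$, the parameters $c_k,\delta_k$ and the iterates of
the chain are then measurable functions on $\Omega$. They are bounded, since
$\delta_0\le1$ and $\delta_{k+1}\le h\delta_k/4$ in \eqref{eq:renew}.

On the Hilbert space $\mathcal H=L^2(\Omega;\R^{T+2})$ define
$\mathbf F(X)\coloneqq\E[F(X)]$, where $F$ is the random chain. This function is
convex and $1$-smooth, and its gradient is computed pointwise on $\Omega$. It is
nonnegative and vanishes at $0$. Let $X_0$ be the constant $(1,0,\ldots,0)$, which
has norm one. The GD iterate $X_t$ of $\mathbf F$ is the random iterate of the
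chain. By Lemma~\ref{lem:random}, $\mathbf F(X_t)$ is at least the right-hand
side of \eqref{eq:oracle}. Moreover, $X_t$, $\mathbf F(X_t)$ and
$\mathbf g_t\coloneqq\nabla\mathbf F(X_t)$ depend only on $h_0,\ldots,h_{t-1}$.

\medskip\noindent\textbf{Step 2: interaction with the rule.}
We define the stepsizes inductively, together with a linear isometry $U$ from a
growing subspace of $\mathcal H$ into $\R^d$. Suppose that $t<T$ and that
$h_0,\ldots,h_{t-1}$ are known. Extend $U$ to
$\operatorname{span}\{\mathbf g_0,\ldots,\mathbf g_t\}$. Report to the rule the
point $x_t\coloneqq x_0+U(X_t-X_0)$, the value $\mathbf F(X_t)$ and the gradient
$U\mathbf g_t$. Let $h_t$ be its answer. This produces one deterministic sequence
of stepsizes, to which Step~1 applies.

Now extend $U$ to
$\mathcal V=\operatorname{span}\{X_0,\mathbf g_0,\ldots,\mathbf g_{T-1}\}$, whose
dimension is at most $T+1\le d$. With $U^*:\R^d\to\mathcal V$ the adjoint, set
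\[
 f(x)\coloneqq\mathbf F\big(X_0+U^*(x-x_0)\big),\qquad x_\star\coloneqq x_0-UX_0 .
\]
Then $f$ is convex, $1$-smooth and nonnegative, $f(x_\star)=0$, and
$\|x_0-x_\star\|=1$. We have $f(x_t)=\mathbf F(X_t)$ for $t\le T$. For $t<T$ we
have $\nabla f(x_t)=U\mathbf g_t$, because $\mathbf g_t\in\mathcal V$. Hence the
rule, when run on $f$, produces exactly the stepsizes $h_t$ and the iterates
$x_t$. \qed

\section{Averaging over scales and completion of the lower bounds}
\label{sec:scales}

\subsection{A logarithmic integral}

The exponent $5/3$ comes from the following inequality, proved in
Appendix~\ref{app:integral}.

\begin{lemma}
\label{lem:integral}
We have $\displaystyle\int_0^\infty u^{-8/5}\log\mu(u)\,du>0$.
\end{lemma}

By \eqref{eq:mu}, the function $\mu$ is convex, $\mu(0)=1$, and
$\mu(u)\ge e^{-u}$. In particular, $\log\mu$ is nonpositive on an initial
interval and positive afterward. Therefore
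\begin{equation}
 \int_a^b u^{-8/5}\log\mu(u)\,du\ge
 \min\Big\{0,\int_0^b u^{-8/5}\log\mu(u)\,du\Big\},\qquad 0\le a\le b\le\infty.
 \label{eq:truncate}
\end{equation}
By Lemma~\ref{lem:integral}, there is a constant $b_0\ge1$ such that the
right-hand side is zero whenever $b_0\le b\le\infty$.

\subsection{Proof of Theorem~\ref{thm:lower}}

Apply Proposition~\ref{prop:oracle} with
\[
 \omega(d\lambda)=\tfrac35\,\lambda_0^{3/5}\lambda^{-8/5}\,
 \mathbf 1_{\lambda\ge\lambda_0}\,d\lambda,
 \qquad\lambda_0\coloneqq\big(5(T+1)\big)^{-5/3}.
\]
The substitution $u=\lambda h$ and \eqref{eq:truncate} give
$\int\log\mu(\lambda h)\,\omega(d\lambda)\ge0$ for every $h>0$, and this is
trivial for $h=0$. Next, $Q(\lambda)\le(1+\sqrt2\lambda)^2$, and
$q\int_0^\infty\lambda^{-1-q}\log(1+a\lambda)\,d\lambda=\pi a^q/\sin(\pi q)$ for
$a>0$ and $0<q<1$. Hence
\[
 \int\log Q\,d\omega\le\frac{2^{13/10}\pi}{\sin(3\pi/5)}\,\lambda_0^{3/5}
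 \le\frac{8.14}{5(T+1)}.
\]
In \eqref{eq:oracle}, bound the numerator $\lambda$ below by $\lambda_0$ and apply
Jensen's inequality. For every $t\le T$ this gives
\[
 f(x_t)\ge\frac{\lambda_0}{4}\,e^{-8.14/5}\ge\frac1{300\,(T+1)^{5/3}}.
\]
This proves Theorem~\ref{thm:lower}. \qed

\subsection{Proof of Theorem~\ref{thm:best}}

Write $p=\psil$. We use two known results, both with $L=1$.
\begin{enumerate}[label=(\Alph*)]
\item \citep{ap} For each $\kappa\ge1$ there is a schedule of length
$O(\kappa^{1/p})$ whose last iterate has objective gap at most
$\|x_0-x_\star\|^2/(4\kappa)$ on every $f\in\cF_{0,1}(\R^d)$. On
$1/\kappa$-strongly convex functions it therefore halves the squared distance to
the minimizer.
\item \citep[the step-count theorem, see Section~1.2 there]{jh} There is an
absolute constant $C$ with the following property. Let $\kappa>1$ and
$h\in\R^n$. Suppose that the supremum of $\|x_n-x_\star\|^2/\|x_0-x_\star\|^2$,
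over all dimensions, all $1$-smooth $1/\kappa$-strongly convex functions and all
$x_0\ne x_\star$, is less than one. Then $\#\{s:h_s\ge a\}\le Cna^{-1/p}$ for
$0<a\le\kappa$.
\end{enumerate}

Put $\kappa\coloneqq(T/\log T)^p$. Call a time $t\in\{0,\ldots,T\}$
\emph{unstable} if some $1$-smooth $1/\kappa$-strongly convex instance with
initial distance one has $\|x_t-x_\star\|^2\ge T$. That instance has objective gap
at least $T/(2\kappa)$ at time $t$. Call the other times \emph{stable}. Time $0$
is stable.

\medskip\noindent\textbf{Step 1: stepsizes before a stable time.}
Let $t$ be stable. Append $\lceil\log_2T\rceil+1$ copies of the schedule in (A)
to $h_0,\ldots,h_{t-1}$. The result has length $O(T)$ and satisfies the
hypothesis of (B). Integrating the conclusion of (B) over $a\in(0,\kappa]$ gives
\begin{equation}
 \sum_{s<t}\min\{h_s/\kappa,1\}=O(T\kappa^{-1/p})=O(\log T).
 \label{eq:stable}
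\end{equation}

\noindent\textbf{Step 2: one instance for all stable times.}
Let $\epsilon\coloneqq(2\log T)^{-5/3}$. Let $\omega$ be the law of $u/\kappa$,
where $u$ has density proportional to $u^{-8/5}$ on $[\epsilon,1]$. The
normalizing integral is $\frac53(2\log T-1)\ge\log T$. For $b\ge0$, the integral
$\int_\epsilon^1u^{-8/5}\log\mu(bu)\,du$ is at least $-\frac52b$, because
$\mu(u)\ge e^{-u}$. For $b\ge b_0$ it is nonnegative, by \eqref{eq:truncate}.
Using also $\log Q(\lambda)\le2\lambda$, we get
\[
 \int\log\mu(\lambda h)\,\omega(d\lambda)\ge-\frac{5b_0\min\{h/\kappa,1\}}{2\log T},
 \qquad
 \int\log Q\,d\omega\le\frac{5}{\kappa\log T}\le\frac5T .
\]
Now apply Proposition~\ref{prop:oracle}, Jensen's inequality and
\eqref{eq:stable}. They give one instance whose gap is $\Omega(\epsilon/\kappa)$
at every stable time.

\medskip\noindent\textbf{Step 3: a direct sum.}
Rescale this instance to squared initial distance $1/2$. Rescale the instance of
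each unstable time to squared initial distance $1/(2T)$. Their direct sum is
convex and $1$-smooth, and has initial distance at most one. Its gap is at least
$1/(4\kappa)$ at unstable times and $\Omega(\epsilon/\kappa)$ at stable times.
Finally, $\epsilon/\kappa$ is of order $T^{-p}(\log T)^{p-5/3}$, and
$5/3-p<2/5$. Rescaling to initial distance one completes the proof. \qed

\section{An adaptive rule beyond the silver rate}
\label{sec:upper}

Throughout this section, $f$ is convex and $1$-smooth. We write
\[
 g_t\coloneqq\nabla f(x_t),\qquad G_t\coloneqq\|g_t\|^2,\qquad
 \phi_t\coloneqq f(x_t)-\tfrac12G_t .
\]

\subsection{Certified blocks}

A \emph{block} is a set $I=\{a,\ldots,n\}$ of consecutive times. Give its elements
the weights $w_t=h_t$ for $t<n$ and $w_n=1$. The \emph{mass} of $I$ is
$S=\sum_{t\in I}w_t$, and its \emph{surplus} is
\[
 \Sigma(I)\coloneqq\sum_{t\in I}w_t\big\{2(\phi_t-\phi_n)+(2-w_t)G_t\big\}-S^2G_n .
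\]
We call $I$ \emph{certified} if $\Sigma(I)\ge0$.

Let $i<n$ and $h_i=1+y$ with $y\ge0$. Let $B$ and $\Sigma_{in}$ be the mass and
the surplus of $\{i+1,\ldots,n\}$. Define
\begin{gather}
 \ell_{in}\coloneqq\sum_{t=i}^{n-1}h_t=y+B,\qquad
 H_{in}\coloneqq\frac{\phi_i-\phi_n}{\ell_{in}},\qquad
 P_{in}\coloneqq G_i-H_{in},\qquad X_{in}\coloneqq G_n-H_{in},\notag\\
 \sigma_{in}\coloneqq y^2P_{in}-B^2X_{in}-\Sigma_{in}.
 \label{eq:sigma}
\end{gather}
A rule can compute all of these quantities at time $n$. The next lemma is proved
in Appendix~\ref{app:blocks}.

\begin{lemma}
\label{lem:blocks}
The following statements hold along every GD trajectory with nonnegative
stepsizes.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\{0,\ldots,n\}$ is certified and has mass $S$, then
$f(x_n)-f(x_\star)\le\|x_0-x_\star\|^2/(2S)$.
\item If $h_t\le\sqrt2$, then $\{t,t+1\}$ is certified.
\item If $i<n$ and $h_i\ge1$, then $\sigma_{in}\ge0$. If also $i<k<n$ and
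$h_k\ge1$, then
\begin{equation}
\begin{split}
 \sigma_{in}-\sigma_{ik}-\sigma_{kn}
 &=\ell_{ik}\ell_{kn}(H_{ik}-H_{kn})\\
 &=\ell_{ik}\ell_{in}(H_{ik}-H_{in})
 =\ell_{kn}\ell_{in}(H_{in}-H_{kn}).
\end{split}
 \label{eq:three}
\end{equation}
\item Let $I_1$ be a block of mass $A$ that ends at $i$. Let $h_i=1+y\ge1$, and
let $\{i+1,\ldots,n\}$ have mass $B$. Their union $I$ has mass $S=A+y+B$, and
\begin{align}
 \Sigma(I)&=\Sigma(I_1)+\frac{S^2}{B^2}\Sigma_{in}
 +\Big(\frac{S^2}{B^2}-1\Big)\sigma_{in}
 +\Big(A^2-\frac{S^2y^2}{B^2}\Big)P_{in},\label{eq:joinP}\\
 \Sigma(I)&=\Sigma(I_1)+\frac{A^2}{y^2}\Sigma_{in}
 +\Big(\frac{A^2}{y^2}-1\Big)\sigma_{in}
 -\Big(S^2-\frac{A^2B^2}{y^2}\Big)X_{in}\qquad(y>0).\label{eq:joinX}
\end{align}
\end{enumerate}
\end{lemma}

We call the join in (d) \emph{balanced} if $yS=AB$. By \eqref{eq:joinP}, a
balanced join of certified blocks is certified. The silver recursion is the
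balanced join with $A=B=S/\rho$ and $y=S/\rho^2$.

\subsection{A composite block with two endings}

Fix a small $\alpha>0$, and set
\begin{gather*}
 A\coloneqq\rho^2+\alpha,\qquad y\coloneqq\rho-\alpha,\qquad
 b\coloneqq1-\alpha,\qquad v\coloneqq\rho^{-1}+2\alpha,\\
 \beta\coloneqq\frac{A^2}{\rho^2}-y^2,\qquad
 \gamma\coloneqq\rho^2-\frac{b^4}{v^2},\qquad
 \Lambda\coloneqq\frac{\rho^2}{\gamma}-1,\\
 \delta\coloneqq\frac{\gamma}{(b+v)(b^2/v^2-1)},\qquad
 \vartheta\coloneqq\frac{(\Lambda+1)\beta}{y^2+\beta},\qquad
 \Gamma\coloneqq(y+\rho)(y+\rho^2).
\end{gather*}
Define $u$ and $D$ by
\begin{equation}
 u+D=\rho^2-\rho-\delta,\qquad(\rho+\delta)D=\rho^2\sqrt{1-\vartheta}\,u.
 \label{eq:uD}
\end{equation}
As $\alpha\downarrow0$, we have $\beta\sim2(1+\rho)\alpha$ and
$\gamma\sim4\rho^2(1+\rho)\alpha$. Consequently,
\begin{equation}
\begin{gathered}
 \delta\to0,\qquad\Lambda\beta\to\tfrac12,\qquad
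 \vartheta\to\vartheta_0\coloneqq\frac1{2\rho^2},\\
 u\to u_0\coloneqq\frac{1+\rho}{1+\rho\sqrt{1-\vartheta_0}}=1.03\ldots,\qquad
 D\to1+\rho-u_0<\rho.
\end{gathered}
 \label{eq:limits}
\end{equation}
We take $\alpha$ so small that all these parameters are positive, $\vartheta<1$,
$\delta\le\min\{b,D\}$ and $u\le\rho$.

Fix a scale $s\ge1/\delta$. Let $[m]$ denote a certified block of mass $sm$, and
let $\langle z\rangle$ denote a joining step of size $1+sz$. In the rest of this
subsection we measure masses, excesses and the lengths $\ell$ in units of $s$,
and the quantities $\Sigma$ and $\sigma$ in units of $s^2$. By homogeneity,
\eqref{eq:sigma}--\eqref{eq:joinX} keep their form.

The composite block begins with
\[
 [A]\ \langle y\rangle\ [b]\ \langle v\rangle\ [b].
\]
Let $i<j<k$ be the last times of these three blocks. Note that
$\{i+1,\ldots,k\}$ has mass $2b+v=\rho$. At time $k$ the rule computes
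\[
 \widehat P\coloneqq P_{ik}-\frac{\sigma_{ik}}{\Gamma},\qquad
 Z\coloneqq\Sigma_{ik}+\beta\widehat P,
\]
and continues with
\[
 \langle1\rangle\ [\rho]\quad\text{if }Z\ge0,
 \qquad\qquad
 \langle0\rangle\ [\delta]\ \langle u\rangle\ [D]\quad\text{if }Z<0.
\]
Let $n$ be the last time and $I$ the whole block. With either ending,
$\{i+1,\ldots,n\}$ has mass $\rho^2$, and $I$ has mass $A+y+\rho^2=\rho^3$.

\begin{proposition}
\label{prop:composite}
There is an absolute constant $\alpha_0>0$ such that, for
$0<\alpha\le\alpha_0$, the block $I$ is always certified.
\end{proposition}

\begin{proof}
Identity \eqref{eq:joinP} for the join at $i$ gives
\begin{equation}
 \rho^{-2}\Sigma(I)\ge\Sigma_{in}+\beta P_{in}+(1-\rho^{-2})\sigma_{in}.
 \label{eq:top}
\end{equation}
With either ending, $\ell_{ik}\ell_{in}=\Gamma$. Thus \eqref{eq:three} gives
\begin{equation}
 P_{in}=\widehat P+\frac{\sigma_{in}-\sigma_{kn}}{\Gamma}.
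 \label{eq:predict}
\end{equation}

\noindent\textbf{Case 1: $Z\ge0$.}
Within $\{i+1,\ldots,n\}$, the join at $k$ is balanced. So \eqref{eq:joinP} gives
$\Sigma_{in}\ge\Sigma_{ik}+(\rho^2-1)\sigma_{kn}$. By \eqref{eq:top} and
\eqref{eq:predict},
\[
 \rho^{-2}\Sigma(I)\ge Z+\big(\rho^2-1-\beta/\Gamma\big)\sigma_{kn}.
\]
This is nonnegative for small $\alpha$.

\medskip\noindent\textbf{Case 2: $Z<0$.}
Let $m$ be the last time of the block $[\delta]$. We first show that this short
block reverses and amplifies a deficit:
\begin{equation}
 \Sigma_{im}\ge-\Lambda\Sigma_{ik}.
 \label{eq:reverse}
\end{equation}
Apply \eqref{eq:joinX} to the join at $j$ within $\{i+1,\ldots,k\}$. Since
$\ell_{jk}=b+v$, the definition of $\delta$ gives
\[
 \Sigma_{ik}\ge\Big(\frac{b^2}{v^2}-1\Big)\sigma_{jk}-\gamma X_{jk}
 =-\gamma\Big(X_{jk}-\frac{\sigma_{jk}}{\ell_{jk}\delta}\Big).
\]
Next use \eqref{eq:three} for $j<k<m$, with $\ell_{km}=\delta$ and
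$\sigma_{jm}\ge0$. It yields
\[
 P_{km}=X_{jk}+H_{jk}-H_{km}
 \ge X_{jk}-\frac{\sigma_{jk}+\sigma_{km}}{\ell_{jk}\delta}
 \ge-\frac{\Sigma_{ik}}\gamma-\frac{\sigma_{km}}{\delta^2},
\]
where the last step also uses $\delta\le\ell_{jk}$. The join at $k$ within
$\{i+1,\ldots,m\}$ has zero excess, so \eqref{eq:joinP} gives
\[
 \Sigma_{im}\ge\Sigma_{ik}+\frac{\rho^2}{\delta^2}\sigma_{km}+\rho^2P_{km}
 \ge\Big(1-\frac{\rho^2}\gamma\Big)\Sigma_{ik}.
\]
This is \eqref{eq:reverse}.

Now apply \eqref{eq:joinX} to the join at $m$ within $\{i+1,\ldots,n\}$. By
\eqref{eq:uD} and $u\le\rho+\delta$,
\[
 \Sigma_{in}\ge\Sigma_{im}-\vartheta\rho^4X_{mn}.
\]
By \eqref{eq:three} for $i<m<n$, and by \eqref{eq:sigma},
\[
 X_{mn}=X_{in}+H_{in}-H_{mn}\le X_{in}+\frac{\sigma_{in}}{\ell_{mn}\ell_{in}},
 \qquad
 \rho^4X_{in}=y^2P_{in}-\Sigma_{in}-\sigma_{in}.
\]
Combining these three relations with \eqref{eq:reverse}, we obtain
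\[
 (1-\vartheta)\Sigma_{in}\ge-\Lambda\Sigma_{ik}-\vartheta y^2P_{in}
 -\vartheta\Big(\frac{\rho^4}{\ell_{mn}\ell_{in}}-1\Big)\sigma_{in}.
\]
Multiply \eqref{eq:top} by $1-\vartheta$ and insert this bound. By the definition
of $\vartheta$, the coefficient of $P_{in}$ becomes
$(1-\vartheta)\beta-\vartheta y^2=-\Lambda\beta$. By \eqref{eq:predict},
$P_{in}\le\widehat P+\sigma_{in}/\Gamma$. Hence
\[
 (1-\vartheta)\rho^{-2}\Sigma(I)\ge-\Lambda Z+K\sigma_{in},
\]
where
\[
 K\coloneqq(1-\vartheta)(1-\rho^{-2})
 -\vartheta\Big(\frac{\rho^4}{(u+D)(y+\rho^2)}-1\Big)-\frac{\Lambda\beta}\Gamma .
\]
The number $K$ depends only on $\alpha$. By \eqref{eq:limits}, as
$\alpha\downarrow0$ it tends to
\[
 (1-\vartheta_0)(1-\rho^{-2})-\vartheta_0\Big(\frac\rho2-1\Big)
 -\frac1{4\rho^2(1+\rho)}=0.72\ldots
\]
So $K>0$ for small $\alpha$, and then $\Sigma(I)\ge0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

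\noindent\textbf{Step 1: both endings save iterations.}
We claim that, for small $\alpha$ and $q=1/\psil$,
\begin{equation}
 A^q+2b^q+\max\{\rho^q,\ \delta^q+D^q\}<\rho^{3q}.
 \label{eq:cost}
\end{equation}
Here $\rho^q=2$. By \eqref{eq:limits}, the maximum equals $\rho^q$ when $\alpha$
is small. By concavity of $z\mapsto z^q$,
\[
 A^q+2b^q\le4+\frac{4q\alpha}{\rho^2}+2-2q\alpha<6,
\]
which proves the claim. Fix such an $\alpha\le\alpha_0$. By continuity,
\eqref{eq:cost} also holds for some $q\in(0,1/\psil)$. Fix this $q$ and put
$\varepsilon_0\coloneqq1/q-\psil$.

\medskip\noindent\textbf{Step 2: the recursion.}
For each real $S\ge1$ we define a procedure that produces a certified block of
mass exactly $S$ from any starting point.
\begin{itemize}
\item If $S\le\rho$, take one step of size $S-1$. This block is certified by
Lemma~\ref{lem:blocks}(b).
\item If $\rho<S<\rho^3/\delta$, use the balanced join of two recursively
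produced blocks of mass $S/\rho$.
\item If $S\ge\rho^3/\delta$, use the composite block at scale $s=S/\rho^3$,
producing its sub-blocks recursively.
\end{itemize}
Every recursive call has mass in $[1,S/2]$, so the recursion terminates. Let
$n(S)$ be the largest possible number of iterates in the block. It is bounded by
an absolute constant $C_0$ for $S<\rho^3/\delta$. The sub-blocks of a composite
block partition its iterates. Therefore \eqref{eq:cost} and induction give
$n(S)\le C_0S^q$ for all $S\ge1$.

If $T+1\ge C_0$, run the procedure with $S=((T+1)/C_0)^{1/q}$ and use zero
stepsizes afterward. Lemma~\ref{lem:blocks}(a) gives
\[
 f(x_T)-f(x_\star)\le\tfrac12C_0^{1/q}\,\|x_0-x_\star\|^2\,(T+1)^{-1/q}.
\]
If $T+1<C_0$, the same bound holds by smoothness with all stepsizes zero. \qed

\begin{remark}
We have not optimized the parameters. Numerically, $\alpha=8\cdot10^{-4}$ gives
$\delta\approx0.00936$ and $D\approx2.3727$, and \eqref{eq:cost} then holds with
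$1/q=\psil+10^{-4}$. The proof does not use these values.
\end{remark}

\section{Discussion}
\label{sec:discussion}

At the level of convergence exponents, deterministic adaptive stepsizes lie
strictly between predetermined schedules and momentum. Several questions remain.

\begin{itemize}
\item \textbf{The optimal adaptive exponent.}
We do not expect either of our exponents to be sharp. The lower bound uses a
chain that loses a factor of two at each renewal, and it never transfers
amplitude between scales $\lambda$. The upper bound makes only one binary
decision per composite block.

\item \textbf{Randomized rules and line searches.}
Our hard function depends on the answers of the rule. A single function that is
hard for every stepsize sequence would also cover randomized rules and line
searches. We do not know whether such a function gives an exponent below two.

\item \textbf{Signed adaptive stepsizes.}
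Section~\ref{sec:chain} relies on old links pushing the current margin only
upward. This fails for negative stepsizes.

\item \textbf{The logarithm for the best iterate.}
The logarithm in Theorem~\ref{thm:best} arises because each unstable time
receives its own instance. We expect that it can be removed.
\end{itemize}

\appendix

\section{Proof of Lemma~\ref{lem:integral}}
\label{app:integral}

Define $r(u)\coloneqq\log(e^u\mu(u))$ for $u\le\sqrt2$, and
$r(u)\coloneqq\log(8\mu(u)/u^2)$ for $u>\sqrt2$. The integral in the lemma equals
$J+\int_0^\infty u^{-8/5}r(u)\,du$, where
\[
\begin{split}
 J&\coloneqq-\int_0^{\sqrt2}u^{-3/5}\,du+\int_{\sqrt2}^\infty u^{-8/5}\log\frac{u^2}8\,du\\
 &=-\frac52\,2^{1/5}+2^{-3/10}\Big(\frac{50}9-\frac53\log4\Big)>-0.236 .
\end{split}
\]
By \eqref{eq:mu},
\[
 e^u\mu(u)=\frac12\int_{-u}^\infty\max\Big\{s_+^2,\frac{u^2}4\Big\}e^{-s}\,ds,
 \qquad
 \frac{8\mu(u)}{u^2}=1+\Big(\frac8{u^2}+\frac4u\Big)e^{-3u/2}.
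\]
So $r$ is nonnegative, increasing on $[0,\sqrt2]$ and decreasing on
$(\sqrt2,\infty)$. On any compact interval it is therefore at least the smaller
of its two endpoint values. Evaluating the closed form in \eqref{eq:mu} gives
$r(u_i)\ge r_i$ for the following values.
\begin{center}\small
\setlength{\tabcolsep}{4pt}
\begin{tabular}{c|ccccccccccccc}
$u_i$&0.4&0.6&0.8&1.0&1.1&1.2&1.3&1.5&1.6&1.8&2.0&2.4&3.0\\\hline
$r_i$&.012&.044&.110&.222&.299&.389&.492&.504&.412&.274&.181&.080&.024
\end{tabular}
\end{center}
Consequently,
\[
 \int_0^\infty u^{-8/5}r(u)\,du
 \ge\frac53\sum_{i=1}^{12}\min\{r_i,r_{i+1}\}\big(u_i^{-3/5}-u_{i+1}^{-3/5}\big)>0.247 .
\]
The integral in the lemma thus exceeds $0.011$. \qed

\section{Proof of Lemma~\ref{lem:blocks}}
\label{app:blocks}

Put $z_t\coloneqq x_t-g_t$, $z_\star\coloneqq x_\star$ and
$\phi_\star\coloneqq f(x_\star)$. The standard inequality
$f(x_i)\ge f(x_t)+\langle g_t,x_i-x_t\rangle+\frac12\|g_i-g_t\|^2$ for $1$-smooth
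convex functions is equivalent to
\begin{equation}
 \langle g_t,z_t-z_i\rangle\ge\phi_t-\phi_i ,
 \label{eq:interp}
\end{equation}
where $i$ is any time or $\star$. For a block $I=\{a,\ldots,n\}$ of mass $S$,
write $C(I)\coloneqq\Sigma(I)+S^2G_n$. We have
\[
 \|x_t-z_i\|^2-\|x_t-w_tg_t-z_i\|^2=w_t\big\{2\langle g_t,z_t-z_i\rangle+(2-w_t)G_t\big\}.
\]
Summing over $t\in I$ and using \eqref{eq:interp} gives
\begin{equation}
 \|x_a-z_i\|^2-\|z_n-z_i\|^2\ge C(I)+2S(\phi_n-\phi_i).
 \label{eq:energy}
\end{equation}

\paragraph{Part (a).}
Take $i=\star$ in \eqref{eq:energy}. Since $\Sigma(I)\ge0$,
\[
 \|x_0-x_\star\|^2\ge(S^2-S)G_n+2S\big(f(x_n)-f(x_\star)\big).
\]
The claim follows because $S\ge1$.

\paragraph{Part (b).}
Label the two times $0$ and $1$, and write $h=h_0$. By \eqref{eq:interp},
$\phi_0-\phi_1\ge\langle g_1,(h-1)g_0+g_1\rangle$. Hence
\[
\begin{split}
 \Sigma(\{0,1\})&=2h(\phi_0-\phi_1)+h(2-h)G_0-h(2+h)G_1\\
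 &\ge2h\langle g_0,g_0-g_1\rangle-h^2\|g_0-g_1\|^2 .
\end{split}
\]
Cocoercivity gives $h\langle g_0,g_0-g_1\rangle\ge\|g_0-g_1\|^2$. So the surplus
is at least $(2-h^2)\|g_0-g_1\|^2\ge0$.

\paragraph{Part (d).}
Let $I_2=\{i+1,\ldots,n\}$ and $\Delta=\phi_i-\phi_n$. Definition
\eqref{eq:sigma} can be rewritten as
\begin{equation}
 \sigma_{in}=y^2G_i+(B-y)\Delta-C(I_2).
 \label{eq:sigma2}
\end{equation}
In the union $I$, the weight of time $i$ changes from $1$ to $1+y$. Therefore
\begin{equation}
\begin{split}
 C(I)&=C(I_1)+2(A+y)\Delta-y^2G_i+C(I_2)\\
 &=C(I_1)+(S+A)\Delta-\sigma_{in}.
\end{split}
 \label{eq:Cjoin}
\end{equation}
Since $\Delta=(S-A)H_{in}$, this says that
\[
 \Sigma(I)=\Sigma(I_1)+A^2P_{in}-S^2X_{in}-\sigma_{in}.
\]
Eliminating $X_{in}$ by \eqref{eq:sigma} gives \eqref{eq:joinP}, and eliminating
$P_{in}$ gives \eqref{eq:joinX}.

\paragraph{Part (c).}
Apply \eqref{eq:energy} to $I_2$ twice, with reference points $z_i$ and $z_n$.
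Using $x_{i+1}=z_i-yg_i$, \eqref{eq:interp} and $y\ge0$, we get
\begin{align*}
 C(I_2)&\le y^2G_i-\|z_i-z_n\|^2+2B\Delta,\\
 C(I_2)&\le\|z_i-z_n-yg_i\|^2\le y^2G_i+\|z_i-z_n\|^2-2y\Delta .
\end{align*}
By \eqref{eq:sigma2}, the average of these two bounds is $\sigma_{in}\ge0$.

Now let $i<k<n$. Let $B_1$ be the mass of $\{i+1,\ldots,k\}$, so that
$B=B_1+\ell_{kn}$. Put $\Delta_1=\phi_i-\phi_k$ and $\Delta_2=\phi_k-\phi_n$. By
\eqref{eq:sigma2}, and by \eqref{eq:Cjoin} for the join at $k$,
\[
\begin{split}
 \sigma_{in}-\sigma_{ik}
 &=\ell_{kn}\Delta_1+(B-y)\Delta_2-(B+B_1)\Delta_2+\sigma_{kn}\\
 &=\ell_{kn}\Delta_1-\ell_{ik}\Delta_2+\sigma_{kn}.
\end{split}
\]
This is the first equality in \eqref{eq:three}. The other two follow from
$\ell_{in}=\ell_{ik}+\ell_{kn}$ and
$\ell_{in}H_{in}=\ell_{ik}H_{ik}+\ell_{kn}H_{kn}$. \qed

\end{document}
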